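\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Conj}[The]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large\bf Differences of Two Nef Classes: Non-K\"ahler Threefolds and an Optimal Volume Bound}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} Let $\{\alpha\}$ and $\{\beta\}$ be nef classes on a compact complex $n$-fold $X$. When $X$ is K\"ahler, Tosatti has proved that the volume of $\{\alpha-\beta\}$ is at least $\{\alpha\}^n-n\,\{\alpha\}^{n-1}.\{\beta\}$. We remove the K\"ahler assumption when $n=3$ and $\{\alpha\}^3>0$. We do so by proving the Demailly-P\u{a}un conjecture in dimension three: on any compact complex threefold, a nef class of positive self-intersection contains a K\"ahler current. The bounded mass property, which can fail in this dimension, is not assumed. On these threefolds, and on K\"ahler manifolds of every dimension, we also sharpen the inequality to the best possible one in terms of $\{\alpha\}^n$, $\{\alpha\}^{n-1}.\{\beta\}$ and $\{\alpha\}^{n-2}.\{\beta\}^2$.}

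\section{Introduction}

Let $(X,\omega)$ be a compact connected Hermitian manifold with $\dim_{\C}X=n\geq2$, and let $\{\alpha\},\{\beta\}\in H^{1,1}_{BC}(X,\R)$ be {\bf nef} classes satisfying
\begin{equation}\label{pos}
\{\alpha\}^n-n\,\{\alpha\}^{n-1}.\{\beta\}>0.
\end{equation}
A class is nef if it has smooth representatives $\geq-\varepsilon\omega$ for all $\varepsilon>0$. It is {\bf big} if it contains a K\"ahler current, that is, a current $T\geq\varepsilon\omega$ with $\varepsilon>0$. Big classes exist exactly when $X$ is of {\it class} ${\cal C}$, i.e.\ has a K\"ahler modification [DP04]. On such a manifold, the volume of a class is the supremum of $\int_XT_{ac}^n$ over its positive currents $T$, or zero if there are none. It is positive exactly for big classes [Bou02]. We are concerned with the following statement.

\begin{Conj}{\rm([BDPP13, Conjecture 10.1, $(ii)$])}\label{conj}
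On any compact complex manifold, (\ref{pos}) implies that $\{\alpha-\beta\}$ is big and that
\begin{equation}\label{morse}
\Vol(\{\alpha-\beta\})\geq\{\alpha\}^n-n\,\{\alpha\}^{n-1}.\{\beta\}.
\end{equation}
\end{Conj}

For $X$ K\"ahler, Popovici proved the bigness in [Pop16] and obtained (\ref{morse}) under extra assumptions in [Pop15]. Witt Nystr\"om [WN19] proved (\ref{morse}) on projective manifolds, and Tosatti [Tos26] on all K\"ahler manifolds. The version for general Morse integrals is proved in [LMMQ26] on manifolds of class ${\cal C}$, subject in general to a nonvanishing hypothesis.

For general $X$, the difficulty is to produce any K\"ahler current at all. The case $\{\beta\}=0$ is a conjecture of Demailly and P\u{a}un [DP04, Conjecture 0.8], which for semi-positive classes is known as the transcendental Grauert-Riemenschneider conjecture. It holds on surfaces. In higher dimension, the known results assume that $X$ has special metrics ([Chi16], [Ngu16], [Pop16]) or, more generally, that the masses $\int_X(\omega+dd^cu)^n$ of the metrics $\omega+dd^cu$ are bounded [GL22]. Xia and Zhang [XZ26] have shown that this {\it bounded mass property} fails on a Hopf threefold. Our main result makes no such assumption.

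\begin{The}\label{main}
Let $X$ be any compact complex manifold with $\dim_{\C}X=3$. Every {\bf nef} class $\{\alpha\}$ with $\{\alpha\}^3>0$ is {\bf big}. In particular, if such a class exists, then $X$ is of class ${\cal C}$.
\end{The}

The quantitative statement is as follows. Put
$$\kappa:=\frac{\{\alpha\}^{n-2}.\{\beta\}^2}{\{\alpha\}^{n-1}.\{\beta\}},$$
with $\kappa:=0$ if the denominator vanishes.

\begin{The}\label{vol}
Let $\{\alpha\},\{\beta\}$ be {\bf nef} classes with $\{\alpha\}^n>0$. Suppose that $n=3$, or that $X$ is of class ${\cal C}$. Then $\kappa\geq0$ and
\begin{equation}\label{sharp}
\Vol(\{\alpha-\beta\})\geq\{\alpha\}^n-n\,\{\alpha\}^{n-1}.\{\beta\}\int_0^1(1-\kappa t)_+^{n-1}\,dt.
\end{equation}
In particular, Conjecture \ref{conj} holds for these classes. For all positive values that $\{\alpha\}^n$, $\{\alpha\}^{n-1}.\{\beta\}$, $\{\alpha\}^{n-2}.\{\beta\}^2$ can take, there is an example in which the volume equals the positive part of the right-hand side.
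\end{The}

The bound (\ref{sharp}) is strictly larger than (\ref{morse}) whenever $\kappa>0$. On threefolds, the condition $\{\alpha\}^3>0$ follows from (\ref{pos}) as soon as one of the two classes is semi-positive. We do not settle Conjecture \ref{conj} in full; section \ref{rest} says what remains.

Besides standard pluripotential theory, the proof of Theorem \ref{main} uses three results. We write $dd^c=i\partial\bar\partial$, and $A_u:=A+dd^cu$ for a $(1,1)$-form $A$. The first result concerns envelopes.

\begin{The}{\rm([CZ19])}\label{env}
Let $A$ be a Hermitian metric and $\psi$ a smooth function on a compact complex manifold. The largest $A$-psh function $u\leq\psi$ is of class $C^{1,1}$.
\end{The}

The other two concern multiplier ideal sheaves ${\cal I}(\cdot)$.

\begin{The}{\rm([BP08], [PT18], [HPS18, Theorem 21.1])}\label{direct}
Let $\pi:Y\to U$ be a projective surjective morphism of connected complex manifolds, and let $(L,h)$ be a line bundle on $Y$ with a semi-positively curved singular metric. The fibrewise $L^2$ norm defines a semi-positively curved singular Hermitian metric on $\pi_*(K_{Y/U}\otimes L\otimes{\cal I}(h))$.
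\end{The}

\begin{The}{\rm(a consequence of [DX24, Theorem 1.1])}\label{count}
Let $h$ be a singular metric on ${\cal O}(1)\to\Proj^2$ whose curvature $T$ satisfies $T\geq0$ and $\int T_{ac}^2>0$. For each fixed $d$, we have $H^0(\Proj^2,{\cal O}(j-d)\otimes{\cal I}(h^j))\neq0$ for all large $j$.
\end{The}

The method is the following. For a fixed function $\ell$ with logarithmic poles and every $M\geq 1$, we construct a potential $u$ whose current is at least $cM^{-2}\omega$ on the set $\{u\geq M\ell\}$. Replacing $u$ by its supremum over small neighbourhoods makes the rest of $X$ invisible. In Demailly's regularisation ([Dem92], [Dem94]), which is our model, this operation loses positivity because of the curvature of $T_X$, and the loss is too large for our purpose. We show that $\{\alpha\}^3>0$ yields a {\it singular} metric on $T_X$ whose curvature is bounded below by a multiple of $-\alpha$. Taking suprema over the balls of this metric gives a loss that is exponentially small in $M$.

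\section{Special case of Theorem \ref{vol} when $X$ is of class ${\cal C}$}

By Theorem \ref{main}, this is the only case of Theorem \ref{vol} that needs a proof. The argument is close to the proof of Diskant's inequality in [BFJ09].

After a modification, we may assume that $X$ is K\"ahler. Put $a_j:=\{\alpha\}^{n-j}.\{\beta\}^j\geq0$. If $a_1=0$, then (\ref{sharp}) is Tosatti's inequality (\ref{morse}), so let $a_1>0$. By the differentiability theorem of [Tos26], as long as $\{\alpha-t\beta\}$ is big,
$$\frac{d}{dt}\Vol(\{\alpha-t\beta\})=-n\,\langle\{\alpha-t\beta\}^{n-1}\rangle.\{\beta\}.$$
The movable product on the right is a limit of numbers $P^{n-1}.\mu^*\{\beta\}$. Here $\mu$ is a K\"ahler modification and $\mu^*\{\alpha-t\beta\}=P+\{D\}$, with $P$ nef and $D$ an effective $\R$-divisor. Omitting $\mu^*$, the Hovanskii-Teissier inequalities [Dem93, \S5] give
$$a_1^{n-2}\,(P^{n-1}.\{\beta\})\leq(\{\alpha\}^{n-2}.P.\{\beta\})^{n-1},\qquad 0\leq\{\alpha\}^{n-2}.P.\{\beta\}\leq a_1-ta_2.$$
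So the derivative is at least $-na_1(1-\kappa t)_+^{n-1}$, and integration gives (\ref{sharp}). If the volume reaches zero before $t=1$, the same integration shows that the right-hand side of (\ref{sharp}) is non-positive.

For the last statement, let $a_0,a_1,a_2>0$ satisfy the necessary condition $a_0a_2\leq a_1^2$. Define $x>y\geq0$ by $x^n=a_1^2/a_2$ and $y^n=x^n-a_0$. On the blow-up of $\Proj^n$ at a point, with hyperplane class $h$ and exceptional class $e$, take $\{\alpha\}=xh-ye$ and $\{\beta\}=\kappa xh$. These classes have the prescribed numbers $a_j$. The right-hand side of (\ref{sharp}) is $(1-\kappa)_+^nx^n-y^n$, whose positive part is $\Vol(\{\alpha-\beta\})$. \qed

\section{Applications of envelopes}

An {\it upper test} for an upper semicontinuous (usc) function $u$ at $x$ is a smooth function $\chi$ with $\chi\geq u$ near $x$ and $\chi(x)=u(x)$. We use two standard facts [EGZ11, \S1]. First, $u\not\equiv-\infty$ is $\theta$-psh if and only if $\theta_\chi(x)\geq0$ for all its upper tests. Second, if in dimension $m$ these tests also satisfy $\theta_\chi^m(x)\geq f(x)$ for a continuous form $f$, then $(\theta_u)_{ac}^m\geq f$ almost everywhere.

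The next result replaces the Hahn-Banach arguments of [Chi16], [Pop16] and [Tos26] by Perron's method. This allows the lower bound for the current to depend on its potential. Envelopes were applied to Morse inequalities in [WN19] and [KT21].

\begin{Prop}\label{perron}
Let $(Y,\omega_Y)$ be a compact connected Hermitian $m$-fold. Let $\theta$ be a smooth closed real $(1,1)$-form and $B\geq0$ a smooth $(1,1)$-form. Put $A:=\theta+B$, and assume that $A_w>0$ for some smooth $w$. Let $f\geq0$ be a continuous $(m,m)$-form and $G\geq0$ a continuous function on $Y\times\R$. Suppose that
\begin{equation}\label{hyp}
\inf_u\int_Y\Big(A_u^m-m\,A_u^{m-1}\wedge\big(B+G(\cdot,u)\,\omega_Y\big)\Big)>\int_Yf,
\end{equation}
where $u$ runs over the $C^{1,1}$ functions with $u\leq0$ and $A_u\geq0$.

Then there is a $\theta$-psh function $u$ with $\max u=0$ such that every upper test $\chi$ at any point $x$ satisfies
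$$\theta_\chi\geq G(x,u(x))\,\omega_Y\quad\mbox{and}\quad\theta_\chi^m\geq f\quad\mbox{at }x.$$
\end{Prop}

\pf Let $\gamma$ be a real $(1,1)$-form at $x$. Call $(x,t,\gamma)$ {\it deficient} if at least one of the inequalities $\gamma\geq G(x,t)\,\omega_Y$ and $\gamma^m\geq f$ fails. This is an open condition. If $(x,t,\gamma)$ is deficient and $S:=\gamma+B\geq0$, then
\begin{equation}\label{point}
S^m-m\,S^{m-1}\wedge(B+G(x,t)\,\omega_Y)\leq f.
\end{equation}
Indeed, if the left-hand side is positive, then $S>0$ and $B+G\omega_Y$ has trace less than $1$ with respect to $S$. Thus $\gamma>G\omega_Y$, so deficiency means $\gamma^m<f$. Also $S^m-mS^{m-1}\wedge B\leq\gamma^m$, because $1-\sum b_i\leq\prod(1-b_i)$ for $b_i\in[0,1]$ (cf.\ [Pop15, Lemma 2.1]).

Semiconcave functions are twice differentiable almost everywhere. Let ${\cal S}$ be the set of semiconcave functions $\psi$ on $Y$ such that $(x,\psi(x),\theta_\psi(x))$ is deficient for almost every $x\in\{\psi\leq0\}$. It contains the positive constants and is stable under finite minima.

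We claim that $\max\psi\geq0$ for every $\psi\in{\cal S}$. Suppose instead that $\psi<0$. Convolution and a partition of unity give smooth functions $\psi_j<0$ converging uniformly to $\psi$, with $dd^c\psi_j\leq C\omega_Y$ and $dd^c\psi_j\to dd^c\psi$ almost everywhere. The set $D_j$ where $(x,\psi_j,\theta_{\psi_j})$ is not deficient therefore has measure tending to $0$.

Let $u_j$ be the largest $A$-psh function below $\psi_j$. It is $C^{1,1}$ by Theorem \ref{env} applied to $A_w$. Almost everywhere, $A_{u_j}^m=0$ on $\{u_j<\psi_j\}$ and $A_{u_j}=A_{\psi_j}$ on $\{u_j=\psi_j\}$. By (\ref{point}), the integrand in (\ref{hyp}) for $u_j$ is at most $f$ outside $D_j$. On $D_j$ it is at most $C'\omega_Y^m$. This contradicts (\ref{hyp}) for large $j$ and proves the claim.

Put $u:=\inf_{\psi\in{\cal S}}\psi$, which is usc and $\leq0$. By the claim, the compact sets $\{\psi\geq0\}$ have the finite intersection property, so $\max u=0$.

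Suppose that $\chi$ is an upper test for $u$ at $x$ and that $(x,u(x),\theta_\chi(x))$ is deficient. Add $|z-x|^4$ to $\chi$. We can then find a small closed ball $P$ about $x$ and $\varepsilon>0$ such that $(y,\chi(y)-\varepsilon,\theta_\chi(y))$ is deficient for all $y\in P$, and $\chi-\varepsilon>u$ on $\partial P$. By compactness, some $\psi\in{\cal S}$ satisfies $\psi<\chi-\varepsilon$ on $\partial P$. Replacing $\psi$ by $\min(\psi,\chi-\varepsilon)$ on $P$ gives an element of ${\cal S}$ that is smaller than $u$ at $x$, a contradiction. So both inequalities hold for all upper tests, and $u$ is $\theta$-psh because $G\geq0$. \qed

When $A$ and $B$ are K\"ahler and $G=0$, Proposition \ref{perron} gives another proof of (\ref{morse}).

From here to the end of section \ref{current}, {\it $X$ is a threefold and $\theta$ is a smooth representative of a nef class with $\{\theta\}^3>0$.} We choose $\omega$ with $dd^c\omega^2=0$ [Gau77]. Gauduchon metrics were used in a related way for nef classes on threefolds in [TW12].

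Let $\pi:Y\to X$ be holomorphic, let $\Theta$ be a closed $(1,1)$-form on $Y$, and put $B=b\,\pi^*\omega$ and $A=\Theta+B$, with $b>0$ constant. Since $B^4=0$,
\begin{equation}\label{coh}
A_u^m-mA_u^{m-1}\wedge B=\Theta_u^m-\binom m2\Theta_u^{m-2}\wedge B^2-2\binom m3\Theta_u^{m-3}\wedge B^3.
\end{equation}
No term is linear in $B$, and both $B^2$ and $B^3$ are $dd^c$-closed. By Stokes, {\it the integral of (\ref{coh}) does not depend on $u$.}

\begin{Cor}\label{psef}
$(i)$ For every smooth closed real $(1,1)$-form $\gamma$ on $X$, the class $\{C\theta-\gamma\}$ contains a positive current when $C$ is large.

$(ii)$ Let $\pi:Y=\Proj(\Omega^1_X)\to X$, so that $\pi_*{\cal O}(1)=\Omega^1_X$. Let $\xi$ be the curvature of a smooth metric on ${\cal O}(1)$ that is positive along the fibres. When $C$ is large, there is a current $T=\xi+C\pi^*\theta+dd^c\varphi\geq0$ with $T_{ac}>0$ almost everywhere.
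\end{Cor}

\pf Take $\Theta=C\theta-\gamma$ on $X$, resp.\ $\Theta=\xi+C\pi^*\theta$ on $Y$. Fix $b$ such that $(b-1)\omega-\gamma>0$, resp.\ $\xi+(b-1)\pi^*\omega>0$. By nefness, for each $C>0$ there is a smooth $w$ with $A_w>0$. The integral of (\ref{coh}) is a cubic polynomial in $C$ whose leading coefficient is a positive multiple of $\{\theta\}^3$. For large $C$, apply Proposition \ref{perron} with $G=0$ and a small $f>0$. \qed

\section{Singular metrics and masses on threefolds}

\subsection{A metric on the cotangent bundle}

Call a torsion-free coherent sheaf ${\cal G}$ on $X$ {\it admissible} if there are a smooth closed real $(1,1)$-form $\gamma$ and a singular Hermitian metric on ${\cal G}$ such that $\log|e|^2+\rho$ is psh for all local holomorphic sections $e$ and all local potentials $\rho$ of $\gamma$. As usual, the metric is positive definite almost everywhere. Analytic sets of codimension at least $2$ play no role, since psh functions extend across them.

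Convolution in a local frame writes $e^\rho|\cdot|^2$ as a decreasing limit of smooth Griffiths semi-negative metrics (see [BP08], [PT18]). Hence admissibility passes to tensor products and exterior powers, taken modulo torsion. It clearly passes to subsheaves, and line bundles are admissible. It also passes to duals, because ${\cal G}^*=\Lambda^{r-1}{\cal G}\otimes(\det{\cal G})^{-1}$ wherever ${\cal G}$ is locally free of rank $r$.

\begin{Lem}\label{adm}
The bundle $\Omega^1_X$ is admissible.
\end{Lem}

\pf Take $\varphi$ from Corollary \ref{psef}, $(ii)$, and put
$${\cal F}_j:=\pi_*\big(K_{Y/X}\otimes{\cal O}(j)\otimes{\cal I}(j\varphi)\big),\qquad
{\cal Q}_j:=\pi_*\big(K_{Y/X}\otimes{\cal O}(j-1)\otimes{\cal I}(j\varphi)\big).$$
Over a ball where $\theta=dd^c\rho$, the weight $\varphi+C\rho$ gives a semi-positively curved metric on ${\cal O}(1)$. Theorem \ref{direct} shows that ${\cal F}_j^*$ is admissible, with $\gamma=jC\theta$. Hence so are ${\cal F}_j$ and ${\cal Q}_j\subset{\cal F}_{j-1}$.

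For almost every $x$, Fubini's theorem shows that the restriction of $T$ to $Y_x\simeq\Proj^2$ has an absolutely continuous part that is positive almost everywhere. Moreover, for almost every $x$ and all $j$, the fibre of ${\cal Q}_j$ at $x$ is $H^0(\Proj^2,{\cal O}(j-4)\otimes{\cal I}(j\varphi|_{Y_x}))$, by the Ohsawa-Takegoshi theorem and generic base change. Theorem \ref{count} gives ${\cal Q}_j\neq0$ for large $j$.

Multiplication of polynomials by linear forms now embeds $\Omega^1_X$ in the admissible sheaf ${\cal H}om({\cal Q}_j,{\cal F}_j)$. \qed

\begin{Prop}\label{metric}
After $\theta$ is multiplied by a positive constant, there exist a quasi-psh function $g\leq0$, a $\theta$-psh function $v$ with $C_1g\leq v\leq0$ for some $C_1\geq1$, and semi-positive Hermitian forms $H(x,\cdot)$ on $T^*_xX$ such that:

$(i)$ $\log H+\rho$ is psh on the total space of $T^*X$ wherever $\theta=dd^c\rho$;

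$(ii)$ $e^{2g(x)}|\eta|^2\leq H(x,\eta)\leq e^{g(x)}|\eta|^2$ for all $(x,\eta)\in T^*X$.
\end{Prop}

\pf Let $H_0$ and $\gamma$ be given by Lemma \ref{adm}. Since psh functions are locally bounded above, we may assume that $H_0\leq|\cdot|^2$. Put $g_0:=\log\det H_0\leq0$, the determinant being taken with respect to $\omega$. Then $H_0\geq e^{g_0}|\cdot|^2$, and $g_0$ is $\gamma'$-psh for a smooth closed form $\gamma'$.

By Corollary \ref{psef}, $(i)$, there are a $(C\theta-\gamma-\gamma')$-psh function $g_1\leq0$ and a $\theta$-psh function $v_0\leq0$. Put $g:=g_0+g_1+v_0$, $H:=e^gH_0$, $C_1:=C+1$ and $v:=C_1v_0$. Finally, replace $\theta$ by $C_1\theta$. \qed

Fix $k:=1000\,C_1$, and let $Z\subsetneq X$ be the zero set of the coherent ideal ${\cal I}(kg)$. Define a smooth function $e^\ell$ by patching, with a partition of unity, the sums $\sum|f_j|^2$ of local generators of this ideal. Scale it so that $\ell\leq-1$. Then $Z=\{\ell=-\infty\}$ and
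\begin{equation}\label{ell}
\int_Xe^{\ell-kg}\,\omega^3<\infty,\qquad kg\leq\ell+C.
\end{equation}
The second inequality is the usual consequence of the Ohsawa-Takegoshi theorem [Dem92, \S3].

\subsection{Masses above a logarithmic floor}

Although masses can be unbounded on $X$, they are bounded on the region where the potential lies above a multiple of $\ell$.

\begin{Lem}\label{mass}
Fix $b>0$. There is a constant $C$ such that, for every $M\geq1$ and every $C^{1,1}$ function $u\leq0$ with $b\omega+dd^cu\geq0$,
$$\int_{\{u\geq M\ell-1\}}(b\omega+dd^cu)^2\wedge\omega\leq CM^2.$$
\end{Lem}

\pf Pass to a log resolution of ${\cal I}(kg)$, and replace the pull-back of $\omega$ by a Hermitian metric that dominates it. We obtain finitely many smooth surfaces $E=\{s_E=0\}$, with $\log|s_E|\leq-1$, and a constant $a$ such that
$$M\ell-1\geq aM\min_E\log|s_E|+2.$$
(If $Z$ is empty, blow up a point.) The domain of integration is thus covered by the open sets $\{u>aM\log|s_E|+1\}$. On each of them, $u$ agrees with a regularised maximum of $u$ and $aM\log|s_E|$, which is $C^{1,1}$.

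After dividing this maximum by $M$, it suffices to bound $\int S^2\wedge\omega$ uniformly when
$$S=C\omega+dd^c\psi\geq0,\qquad\psi\in C^{1,1},\qquad|\psi|\leq C\,\big|\log|s_E|\big|.$$
This statement does not depend on the choice of $\omega$. By a conformal change, we may assume that $\omega|_E$ is Gauduchon, that is, $dd^c\omega|_E=0$.

Since $\psi$ is bounded in $L^1$, Stokes gives $\int S\wedge\omega^2=O(1)$ and
$$\int S^2\wedge\omega=\int\psi\,dd^c\psi\wedge dd^c\omega+O(1)=\int S\wedge\psi\,dd^c\omega+O(1).$$
Choose coordinates with $E=\{z_1=0\}$, and view $(2,2)$-forms as Hermitian $3\times3$ matrices. The first diagonal entry of $dd^c\omega$ is $O(|z_1|)$, and the other entries are bounded. For large $C'$, the matrix of $(C'\omega+dd^c|s_E|)\wedge\omega$ dominates a positive multiple of $\operatorname{diag}(1,|z_1|^{-1},|z_1|^{-1})$. As $|z_1|^{1/2}\psi$ is bounded, we get
$$\psi\,dd^c\omega\leq C\,(C'\omega+dd^c|s_E|)\wedge\omega\quad\mbox{outside }E.$$
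The current $dd^c|s_E|$ has integrable coefficients of size $O(|s_E|^{-1})$. One more integration by parts gives
$$\int S\wedge dd^c|s_E|\wedge\omega=\int\psi\,dd^c|s_E|\wedge dd^c\omega+O(1).$$
This is bounded because $|s_E|^{-1}\log|s_E|$ is integrable. \qed

\begin{Prop}\label{gain}
There is $c_0\in(0,1)$ with the following property. For every $M\geq1$, there is a $\theta$-psh function $u_M$ with $\max u_M=0$ whose upper tests at points of $\{u_M\geq M\ell\}$ satisfy $\theta_\chi\geq c_0M^{-2}\omega$.
\end{Prop}

\pf Apply Proposition \ref{perron} on $X$ with $f=0$ and $B=\varepsilon\omega$. Here $\varepsilon>0$ is fixed so small that the integral of (\ref{coh}) exceeds $\{\theta\}^3/2$. Take
$$G(x,t):=c_0M^{-2}\min\big(1,(t-M\ell(x)+1)_+\big),$$
which is continuous on $X\times\R$. By Lemma \ref{mass}, (\ref{hyp}) holds for a small $c_0$ independent of $M$. \qed

\section{Construction of the K\"ahler current}\label{current}

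\subsection{Reachable sets}

Fix finitely many small coordinate balls $V_i\Subset U_i\Subset U_i'$ such that the $V_i$ cover $X$. Choose smooth functions $\rho_i,p_i$ on $X$ with $|\rho_i|\leq1$, $0\leq p_i\leq1$ and
$$dd^c\rho_i=\theta,\qquad c_1\omega\leq dd^cp_i\leq\omega\qquad\mbox{on }U_i',$$
for some $c_1>0$.

An {\it $H$-path} is a Lipschitz path $\gamma$ such that, at almost every time, $|\eta(\gamma')|^2\leq H(\gamma,\eta)$ for all covectors $\eta$. For $\sigma\in\R$, let $R_i(x,\sigma)$ be the set of points reached from $x$ by $e^{\rho_i}H$-paths of duration $e^{\sigma/2}$. Equivalently, one can use $e^{\sigma+\rho_i}H$-paths of duration $1$.

Paths may pause, so this set contains their intermediate points and increases with $\sigma$. It is compact and depends upper semicontinuously on $(x,\sigma)$ (see the Appendix). For $x\notin Z$, we abbreviate
$$R:=R_i(x,\sigma),\qquad L:=\min_R|\ell|\in[1,|\ell(x)|],\qquad\sigma_-:=\max(-\sigma,0).$$

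\begin{Lem}\label{reach}
There are constants $c>0$ and $C_0\geq1$ such that, for all $i$, all $x\notin Z$ and all $\sigma$:

$(a)$ for $0<t\leq1$, every point of the ball $B(x,ct^4e^{\ell(x)})$ is reached from $x$ in time $t$ by an $e^{\rho_i}H$-path;

$(b)$ $R\subset B(x,C_0e^{(\sigma-L/k)/2})$;

$(c)$ $\max_Ru\geq-C_0(L+\sigma_-)$ for every $\theta$-psh function $u$ with $\max_Xu=0$;

$(d)$ $\max_Rv\geq-(L+\sigma_-)/32-C_0$.
\end{Lem}

\pf $(a)$ By the lower bound on $H$, a curve can be traversed in time $C\int e^{-g}$, the integral being taken with respect to arc length. Since $e^\ell$ is Lipschitz, we have $e^\ell\geq e^{\ell(x)}/2$ on a ball about $x$ of radius $c'e^{\ell(x)}$. On that ball, (\ref{ell}) gives $\|e^{-g}\|_{L^8}\leq Ce^{-\ell(x)/8}$.

Let $d:=|y-x|\leq ct^4e^{\ell(x)}$, with $c$ small. Consider the broken segments from $x$ to $y$ through a point of $B(x,d)$. By polar coordinates and H\"older's inequality, the average of $\int e^{-g}$ over these curves is at most
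$$C\int_{B(x,d)}e^{-g(p)}\big(|p-x|^{-5}+|p-y|^{-5}\big)\,dp\leq Cd^{1/4}e^{-\ell(x)/8}\leq Cc^{1/4}t.$$
This proves $(a)$.

$(b)$ By the upper bound on $H$ and (\ref{ell}), the speed on $R$ is at most $Ce^{-L/2k}$.

$(c)$ and $(d)$ Take a path that ends at a point where $\ell=-L$, and stop it a time $t:=\min(e^{\sigma/2},c''e^{-L})$ before its end. If $c''$ is small, then $e^\ell\geq e^{-L}/2$ at the stopping point. By $(a)$, $R$ contains a ball of radius $C^{-1}e^{-2\sigma_--5L}$ on which $e^\ell\geq e^{-L}/4$. Its volume is at least $C^{-1}e^{-12\sigma_--30L}$.

Now $(c)$ follows from the uniform bound $\int_Xe^{-\varepsilon u}\omega^3\leq C$, which holds for some $\varepsilon>0$ and all normalised $\theta$-psh functions. Since $1000\,v\geq kg$, (\ref{ell}) gives $\int_Xe^{\ell-1000v}\omega^3<\infty$. Hence $1000\max_Rv\geq-12\sigma_--31L-C$, which implies $(d)$. \qed

\subsection{Proof of Theorem \ref{main}}

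{\bf Step 1. The data.} Put
$$\lambda:=2C_0,\qquad a:=\frac1{kC_0},\qquad M_0:=8C_0.$$
By nefness, there is a smooth $\phi\leq0$ with $\theta_\phi\geq-ac_0M_0^{-2}\omega$. Put $w_0:=(1-a)\phi+au_{M_0}$. Since $w_0\leq au_{M_0}$, Proposition \ref{gain} shows that
\begin{equation}\label{w0}
\theta_\chi\geq0\ \mbox{ for all upper tests $\chi$ of $w_0$ at points of }\{w_0\geq aM_0\ell\}.
\end{equation}

These objects are now fixed. Let $s$ be a large parameter; the constants below do not depend on it. Put
$$M:=8C_0s,\qquad\delta:=c_0M^{-2},\qquad u:=u_M,\qquad w:=\max(v,\,w_0-s/4)\leq0.$$
Define two usc functions on $X\times\R$ by
$$F_i(x,\sigma):=\max_{R_i(x,\sigma)}(u+\rho_i-\delta p_i),\qquad b_i(x,\sigma):=\sigma+\max_{R_i(x,\sigma)}(w+\rho_i).$$
For $x\in U_i\setminus Z$, set
\begin{equation}\label{Phi}
\Phi_i(x):=\inf\{F_i(x,\sigma)-\lambda\sigma\ :\ b_i(x,\sigma)<-s\}.
\end{equation}
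The function $F_i$ carries the strict positivity of $u$, and the constraint on $b_i$ keeps the reachable set small.

\medskip\noindent{\bf Step 2. The reachable sets are small.} Lemma \ref{reach}, $(c)$, applied to $u_{M_0}$, gives $\max_Rw\geq-(L+\sigma_-)/k-s/4-C$. So $b_i(x,\sigma)<-s$ implies
$$\sigma-\sigma_-/k-L/k\leq-3s/4+C.$$
Considering each sign of $\sigma$ and using $k\geq8$, we get $\sigma-L/k\leq-2s/3+C$. By Lemma \ref{reach}, $(b)$,
\begin{equation}\label{small}
b_i(x,\sigma)<-s\quad\Longrightarrow\quad R_i(x,\sigma)\subset B(x,r),\qquad r:=Ce^{-s/3}.
\end{equation}
For large $s$, we have $B(x,2r)\subset U_i'$ whenever $x\in U_i$.

\medskip\noindent{\bf Step 3. The relevant range of $\sigma$.} The value $\sigma=-s-2$ satisfies the constraint in (\ref{Phi}), so
\begin{equation}\label{upper}
\Phi_i\leq2C_0(s+2)+1.
\end{equation}
If $\sigma\leq-|\ell(x)|-3s$, then Lemma \ref{reach}, $(c)$, gives
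$$F_i(x,\sigma)-\lambda\sigma\geq C_0(\sigma_--L)-2\geq3C_0s-2.$$
By (\ref{upper}), such values of $\sigma$ do not affect the infimum.

Fix a ball $P\Subset U_i\setminus Z$ on which $\ell$ oscillates by at most $1$. Write $\sigma=\operatorname{Re}\zeta$ and consider the convex set
$${\cal T}:=\{(x,\zeta)\in P\times\C\ :\ \sigma>-\sup\nolimits_P|\ell|-3s\}.$$
Over $P$, the infimum (\ref{Phi}) may be taken in ${\cal T}$, where $\sigma_-\leq|\ell(x)|+3s+1$.

As $e^\ell$ is Lipschitz, Lemma \ref{reach}, $(b)$, gives $e^{-L}\leq e^{\ell(x)}+Ce^{\sigma/2}$. So either $|\ell(x)|\leq L+1$ or $\sigma_-\leq2L+C$. In both cases, for large $s$,
\begin{equation}\label{range}
L+\sigma_-\leq3L+4s\qquad\mbox{on }{\cal T}.
\end{equation}

\medskip\noindent{\bf Step 4. The functions $F_i$ and $b_i$ are psh} on the open set
$${\cal T}':=\{(x,\zeta)\in{\cal T}\ :\ R_i(x,\sigma)\subset U_i'\}.$$
We apply Corollary \ref{local} of the Appendix on $U_i'\times\C$ to the form $e^{\sigma+\rho_i}H$, for which paths keep $\zeta$ constant. Let $f$ be the function being maximised. At each point of ${\cal T}'$, we need a level $t<\max_Rf$ such that, near $R$, all upper tests of $f$ at points of $\{f\geq t\}$ have semi-positive complex Hessian.

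First let $f=u+\rho_i-\delta p_i$. By (\ref{range}) and Lemma \ref{reach}, $(c)$,
$$\max_Ru\geq-7C_0sL\geq-ML+s.$$
Thus $t:=-ML+2<\max_Rf$. Near $R$ we have $M\ell<-ML+1$, so $f\geq t$ implies $u\geq M\ell$ there. Proposition \ref{gain} and $dd^cp_i\leq\omega$ give the required property.

Next let $f=w+\rho_i$. At points where $w=v$, an upper test for $w$ is an upper test for the $\theta$-psh function $v$, so these points cause no difficulty. There are two cases.

Suppose that $L\leq s$. By (\ref{range}) and Lemma \ref{reach}, $(d)$,
$$\max_Rv\geq-7s/32-C_0>-s/4+3.$$
Take $t:=-s/4+2$. On $\{f\geq t\}$ we have $w>-s/4$, hence $w=v$.

Suppose that $L>s$. Then $L+\sigma_-\leq7L$, so for large $s$,
$$\max_Rw_0\geq-7aC_0L-\sup|\phi|\geq-aM_0L+4.$$
Take $t:=-aM_0L-s/4+2<\max_Rf$. At a point near $R$ where $f\geq t$ and $w=w_0-s/4$, we have $w_0\geq-aM_0L+1>aM_0\ell$. So (\ref{w0}) applies.

\medskip\noindent{\bf Step 5. The function $\Phi_i$ is psh.} Let ${\cal D}:=\{b_i<-s\}\cap{\cal T}$. We first check that its closure in ${\cal T}$ lies in ${\cal T}'$. Suppose that $(x_j,\zeta_j)\in{\cal D}$ converges to $(x,\zeta)\in{\cal T}$, and let $\sigma'<\sigma$. Lemma \ref{reach}, $(a)$, gives $R_i(x,\sigma')\subset R_i(x_j,\sigma_j)$ for large $j$. By (\ref{small}), $R_i(x,\sigma')\subset\overline{B(x,r)}$. Since paths are continuous, the same holds for $R_i(x,\sigma)$.

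By Step 4, the open set ${\cal D}$ is therefore locally pseudoconvex in the convex set ${\cal T}$, hence pseudoconvex. Its fibres over $P$ are non-empty vertical strips, because $b_i$ increases with $\sigma$. On ${\cal D}$, the function $F_i-\lambda\sigma$ is psh and independent of $\operatorname{Im}\zeta$.

Kiselman's minimum principle [Kis78] says that, under these conditions, the fibrewise infimum is psh or identically $-\infty$. It is finite by Lemma \ref{reach}, $(c)$, since $\sigma$ is bounded on ${\cal D}$ by Steps 2 and 3. Thus $\Phi_i$ is psh on $U_i\setminus Z$. Put $\psi_i:=\Phi_i-(1+\lambda)\rho_i+\delta p_i$. Then
\begin{equation}\label{strict}
(1+\lambda)\,\theta+dd^c\psi_i\geq c_1\delta\,\omega\qquad\mbox{on }U_i\setminus Z.
\end{equation}

\medskip\noindent{\bf Step 6. Gluing.} Let $x\in(U_i\cap U_j)\setminus Z$ and $b_i(x,\sigma)<-s$. Put $\sigma':=\sigma+\rho_i(x)-\rho_j(x)-Cr$, with $C$ so large that $\sigma'+\rho_j\leq\sigma+\rho_i$ on $B(x,2r)$.

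As long as it stays in this ball, an $e^{\sigma'+\rho_j}H$-path from $x$ is an $e^{\sigma+\rho_i}H$-path. By (\ref{small}), it cannot leave $B(x,r)$ in unit time. Hence
$$R_j(x,\sigma')\subset R_i(x,\sigma)\quad\mbox{and}\quad b_j(x,\sigma')\leq b_i(x,\sigma)<-s.$$
The functions $\rho_i,\rho_j,p_i,p_j$ vary by $O(r)$ on $B(x,r)$. Using $\sigma'$ in the infimum that defines $\Phi_j(x)$, and then taking the infimum over $\sigma$, we get $\psi_j(x)\leq\psi_i(x)+C_2r$. By symmetry, $|\psi_i-\psi_j|\leq C_2r$.

Choose smooth functions $0\leq\tau_i\leq1$ with compact support in $U_i$ and equal to $1$ on $V_i$. Define
$$\psi(x):=\max_{i\,:\,x\in U_i}\big(\psi_i(x)+2C_2r\,\tau_i(x)\big),\qquad x\in X\setminus Z.$$
The $i$-th term does not attain this maximum near $\partial U_i$. So (\ref{strict}) gives
$$(1+\lambda)\,\theta+dd^c\psi\geq(c_1\delta-Cr)\,\omega\qquad\mbox{on }X\setminus Z.$$
By (\ref{upper}), $\psi$ is bounded above. It therefore extends across the analytic set $Z$ with the same inequality.

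Finally, $\delta$ is a fixed positive multiple of $s^{-2}$, whereas $r=Ce^{-s/3}$. For large $s$ we have $c_1\delta-Cr>0$, so the class $\{\theta\}$ contains a K\"ahler current. \qed

\section{Remaining questions in the non-K\"ahler context}\label{rest}

On a manifold not known to be of class ${\cal C}$, it is not clear that intersection numbers of nef classes are non-negative. This is the reason for the hypothesis $\{\alpha\}^3>0$ in Theorem \ref{vol}. In dimension three, it is the only point left open.

\begin{Cor}
Let $X$ be a compact complex threefold.

$(i)$ Conjecture \ref{conj} holds whenever $\{\alpha\}$ or $\{\beta\}$ contains a smooth semi-positive form.

$(ii)$ It holds for all pairs of nef classes on $X$ if and only if $\{\gamma\}^3\geq0$ for every nef class $\{\gamma\}$ on $X$.
\end{Cor}

\pf $(i)$ By (\ref{pos}) and Theorem \ref{vol}, it suffices to show that $\{\alpha\}^2.\{\beta\}\geq0$. This is clear if $\alpha\geq0$. If $\beta\geq0$, choose $\alpha_\varepsilon\in\{\alpha\}$ with $S:=\alpha_\varepsilon+\varepsilon\omega>0$, where $\omega$ is Gauduchon. Then
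$$\{\alpha\}^2.\{\beta\}\geq-2\varepsilon\int_XS\wedge\omega\wedge\beta\geq-C\varepsilon\int_XS\wedge\omega^2=O(\varepsilon).$$

$(ii)$ If $\{\gamma\}^3<0$, then $\alpha=\beta=\gamma$ satisfies (\ref{pos}), although the zero class is not big. Conversely, suppose that all nef classes have non-negative cube. If $X$ is of class ${\cal C}$, Theorem \ref{vol} applies. Otherwise all these cubes vanish by Theorem \ref{main}. By polarisation, so do all triple products of nef classes, and (\ref{pos}) never holds. \qed

We do not know whether a nef class on a threefold can have negative cube. We also leave open the case $n\geq4$ outside class ${\cal C}$. The dimension enters our proof in an essential way in two places: the invariance of the integral of (\ref{coh}), and Lemma \ref{mass}.

\section{Appendix: suprema over reachable sets}

Let $\Omega\subset\C^m$ be open. Let $H(z,\cdot)$ be semi-positive Hermitian forms on covectors such that $\log H$ is psh on $\Omega\times\C^m$. The sets
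$$K(z):=\{y\in\C^m\ :\ |\eta(y)|^2\leq H(z,\eta)\mbox{ for all }\eta\}$$
are compact, convex and locally bounded. A Lipschitz path is an $H$-path if and only if
$$\operatorname{Re}\eta\big(\gamma(t_2)-\gamma(t_1)\big)\leq\int_{t_1}^{t_2}H(\gamma(t),\eta)^{1/2}\,dt\qquad\mbox{for all $\eta$ and }t_1<t_2.$$
Since $H$ is usc, Fatou's lemma shows that uniform limits of $H$-paths are $H$-paths. Together with Ascoli's theorem, this gives the compactness and upper semicontinuity of reachable sets.

For a usc function $f$, let $Qf(z)$ be the maximum of $f(\gamma(1))$ over the $H$-paths with $\gamma(0)=z$. The next lemma is in the spirit of S\l odkowski's analytic multifunctions [Slo81].

\begin{Lem}\label{flow}
Suppose that the $H$-paths of duration at most $1$ starting at $z_0$ stay in a fixed compact subset of $\Omega$. If $f$ is psh on $\Omega$, then $Qf$ is psh near $z_0$.
\end{Lem}

\pf We work on a relatively compact neighbourhood of that compact set. Put
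$$H_\varepsilon:=e^{\varepsilon|z|^2}\big(H*\varrho_\varepsilon+\varepsilon|\eta|^2\big),$$
where $\varrho_\varepsilon$ is a radial mollifier in $z$. This is a smooth Griffiths negative metric. Its dual $h_\varepsilon$ is Griffiths positive; denote its closed unit balls by $K_\varepsilon(z)$. For an integer $N\geq1$, put
$$Ef(z):=\max_{y\in K_\varepsilon(z)}f(z+y/N).$$

The operator $E$ preserves plurisubharmonicity. Indeed, $Ef$ is usc. Let $y_1$ attain the maximum at $z_1$, and extend it to a holomorphic vector field $y(z)$ that is constant in a normal frame for $h_\varepsilon$ at $z_1$. By positivity of the curvature, $|y(z)|_{h_\varepsilon}$ has a local maximum at $z_1$. Hence $Ef(z)\geq f(z+y(z)/N)$ near $z_1$, with equality at $z_1$. This gives the mean value inequality on small discs centred at $z_1$.

So $E^Nf$ is psh where it is defined. It is the maximum of $f$ over the endpoints of the polygons with $N$ steps $z^{j+1}-z^j\in N^{-1}K_\varepsilon(z^j)$.

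As $H\leq H*\varrho_\varepsilon$, we have $K(z')\subset K_\varepsilon(z)$ whenever $|z'-z|$ is small in terms of $\varepsilon$. Choose $N=N(\varepsilon)\geq1/\varepsilon$ large enough. By convexity of $K_\varepsilon(z)$, the points $\gamma(j/N)$ of any $H$-path then form such a polygon. Thus $E^Nf\geq Qf$.

Conversely, $\limsup H_\varepsilon(z',\eta)\leq H(z,\eta)$ as $\varepsilon\to0$ and $z'\to z$. The argument with Fatou's lemma shows that every limit of these polygons as $\varepsilon\to0$ is an $H$-path. Applied up to the first exit time, this shows that the polygons starting near $z_0$ stay in our neighbourhood when $\varepsilon$ is small. It also gives $\limsup E^Nf\leq Qf$.

Near $z_0$, the usc function $Qf$ is therefore a pointwise limit of psh functions that are uniformly bounded above. It satisfies the mean value inequality by Fatou's lemma. \qed

\begin{Cor}\label{local}
Keep the assumption on $z_0$, and let $f$ be usc. Suppose that there is $t<Qf(z_0)$ such that, near the set reachable from $z_0$, every upper test $\chi$ for $f$ at a point of $\{f\geq t\}$ has $dd^c\chi\geq0$ at that point. Then every upper test $\chi$ for $Qf$ at $z_0$ has $dd^c\chi(z_0)\geq0$.
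\end{Cor}

\pf The function $\max(f,t)$ is psh near the reachable set. By Lemma \ref{flow}, $Q\max(f,t)=\max(Qf,t)$ is psh near $z_0$. Since $Qf(z_0)>t$, an upper test for $Qf$ at $z_0$ is also an upper test for this function. \qed

\bigskip\noindent{\bf References.}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{0.7ex}

[BP08] B. Berndtsson, M. P\u{a}un --- {\it Bergman Kernels and the Pseudoeffectivity of Relative Canonical Bundles} --- Duke Math. J. {\bf 145} (2008).

[Bou02] S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002).

[BDPP13] S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell --- {\it The Pseudo-effective Cone of a Compact K\"ahler Manifold and Varieties of Negative Kodaira Dimension} --- J. Alg. Geom. {\bf 22} (2013).

[BFJ09] S. Boucksom, C. Favre, M. Jonsson --- {\it Differentiability of Volumes of Divisors and a Problem of Teissier} --- J. Alg. Geom. {\bf 18} (2009).

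[Chi16] I. Chiose --- {\it The K\"ahler Rank of Compact Complex Manifolds} --- J. Geom. Anal. {\bf 26} (2016).

[CZ19] J. Chu, B. Zhou --- {\it Optimal Regularity of Plurisubharmonic Envelopes on Compact Hermitian Manifolds} --- Sci. China Math. {\bf 62} (2019).

[DX24] T. Darvas, M. Xia --- {\it The Volume of Pseudoeffective Line Bundles and Partial Equilibrium} --- Geom. Topol. {\bf 28} (2024).

[Dem92] J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Alg. Geom. {\bf 1} (1992).

[Dem93] J.-P. Demailly --- {\it A Numerical Criterion for Very Ample Line Bundles} --- J. Diff. Geom. {\bf 37} (1993).

[Dem94] J.-P. Demailly --- {\it Regularization of Closed Positive Currents of Type $(1,1)$ by the Flow of a Chern Connection} --- Aspects Math. {\bf E26}, Vieweg (1994).

[DP04] J.-P. Demailly, M. P\u{a}un --- {\it Numerical Characterization of the K\"ahler Cone of a Compact K\"ahler Manifold} --- Ann. of Math. {\bf 159} (2004).

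[EGZ11] P. Eyssidieux, V. Guedj, A. Zeriahi --- {\it Viscosity Solutions to Degenerate Complex Monge-Amp\`ere Equations} --- Comm. Pure Appl. Math. {\bf 64} (2011).

[Gau77] P. Gauduchon --- {\it Le th\'eor\`eme de l'excentricit\'e nulle} --- C. R. Acad. Sci. Paris {\bf 285} (1977).

[GL22] V. Guedj, C. H. Lu --- {\it Quasi-plurisubharmonic Envelopes 2: Bounds on Monge-Amp\`ere Volumes} --- Algebr. Geom. {\bf 9} (2022).

[HPS18] C. Hacon, M. Popa, C. Schnell --- {\it Algebraic Fiber Spaces over Abelian Varieties: Around a Recent Theorem by Cao and P\u{a}un} --- Contemp. Math. {\bf 712} (2018).

[Kis78] C. O. Kiselman --- {\it The Partial Legendre Transformation for Plurisubharmonic Functions} --- Invent. Math. {\bf 49} (1978).

[KT21] S. Ko\l odziej, V. Tosatti --- {\it Morse-type Integrals on Non-K\"ahler Manifolds} --- Pure Appl. Math. Q. {\bf 17} (2021).

[LMMQ26] B. Liu, X. Ma, G. Marinescu, X. Qin --- {\it Strong Transcendental Holomorphic Morse Inequality on Compact K\"ahler Manifolds} --- arXiv:2612.11167.

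[Ngu16] N. C. Nguyen --- {\it The Complex Monge-Amp\`ere Type Equation on Compact Hermitian Manifolds and Applications} --- Adv. Math. {\bf 286} (2016).

[PT18] M. P\u{a}un, S. Takayama --- {\it Positivity of Twisted Relative Pluricanonical Bundles and Their Direct Images} --- J. Alg. Geom. {\bf 27} (2018).

[Pop15] D. Popovici --- {\it Volume and Self-Intersection of Differences of Two Nef Classes} --- arXiv:1505.03457.

[Pop16] D. Popovici --- {\it Sufficient Bigness Criterion for Differences of Two Nef Classes} --- Math. Ann. {\bf 364} (2016).

[Slo81] Z. S\l odkowski --- {\it Analytic Set-valued Functions and Spectra} --- Math. Ann. {\bf 256} (1981).

[Tos26] V. Tosatti --- {\it Transcendental Morse Inequality on K\"ahler Manifolds} --- arXiv:2608.30153.

[TW12] V. Tosatti, B. Weinkove --- {\it Plurisubharmonic Functions and Nef Classes on Complex Manifolds} --- Proc. Amer. Math. Soc. {\bf 140} (2012).

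[WN19] D. Witt Nystr\"om --- {\it Duality between the Pseudoeffective and the Movable Cone on a Projective Manifold} (with an appendix by S. Boucksom) --- J. Amer. Math. Soc. {\bf 32} (2019).

[XZ26] M. Xia, K. Zhang --- {\it A Counterexample to the Bounded Mass Property} --- arXiv:2608.21053.

}

\end{document}
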